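\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
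\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hausdorff measure on the regular set of $\RCD(K,N)$ spaces]
{Densities and Hausdorff measure on the regular set of collapsed $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space of essential dimension $n$. We show that $\meas$ has a positive and finite $n$-dimensional density at every regular point outside a set of codimension at least two, a bound which is attained for every $n\ge 3$. Hence $\meas$ and $\haus^n$ are mutually absolutely continuous on the whole regular set, and the $\meas$-negligible sets are exactly the purely $n$-unrectifiable ones. We also prove that Colding's volume estimate holds for $\haus^n$ on Reifenberg flat balls, with no noncollapsing assumption.
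\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a smooth $n$-dimensional Riemannian manifold, a measure $\meas$ with a smooth positive weight is tied to the distance by three elementary facts:
\begin{itemize}
\item[i)] the ratio $\meas(B_r(x))/\omega_nr^n$ has a positive and finite limit as $r\to0$, at every point $x$;
\item[ii)] $\meas$ and the Hausdorff measure $\haus^n$ have the same negligible sets;
\item[iii)] small balls have almost Euclidean $\haus^n$-measure.
\end{itemize}
On noncollapsed $\RCD(K,n)$ spaces, counterparts of these facts follow from the Bishop--Gromov inequality and from volume convergence \cite{Colding97,CC97,DPG18}. On a collapsed space the exponent in the Bishop--Gromov inequality is larger than the dimension, and the monotonicity behind these arguments is lost.
\medskip

Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$, and let $\Reg_k$ be the set of points whose only tangent cone is $\setR^k$. The \emph{reduced regular set} of Ambrosio, Honda and Tewodrose \cite{AHT18} is
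\[
\Reg_k^*:=\Big\{x\in\Reg_k\,:\,\theta_k(x):=\lim_{r\to0}\frac{\meas(B_r(x))}{\omega_kr^k}\ \text{ exists and belongs to }(0,\infty)\Big\}\,.
\]
The following statement summarizes the structure theory, which goes back to Cheeger and Colding \cite{CC00} for Ricci limits and relies on \cite{MN19,KM18,DMR17,GP21}.

\begin{theorem}[\cite{BS20} and Theorem 4.1 in \cite{AHT18}]\label{thm:known}
There is an integer $1\le n\le N$, the essential dimension of $X$, such that $\meas(X\setminus\Reg_n^*)=0$. For every $k$, the measures $\meas\res\Reg_k^*$ and $\haus^k\res\Reg_k^*$ are mutually absolutely continuous, and $\meas\res\Reg_k^*=\theta_k\haus^k\res\Reg_k^*$.
\end{theorem}

In particular $\meas\ll\haus^n$. The converse fails on $X$, since the singular set can have Hausdorff dimension larger than $n$, as shown by Pan and Wei \cite{PW22}. On the regular set, the converse has been available only after discarding $\Reg_n\setminus\Reg_n^*$, see \cite{AHT18,Honda20}. This leaves the question whether
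\begin{equation}\label{eq:question}
\haus^k(\Reg_k\setminus\Reg_k^*)=0\,.
\end{equation}
The definition of regular point gives only $r^{k+\eps}\le\meas(B_r(x))\le r^{k-\eps}$ for small $r$, which does not even show that $\haus^k\res\Reg_k$ is $\sigma$-finite.

The finest information known to us concerns functions of bounded variation. Their total variation is concentrated on $\Reg_n$ by Bru\'e, Pasqualetto and Semola \cite{BPS21}, and on $\Reg_n^*$ by Antonelli, Brena and Pasqualetto \cite{ABP24}. These statements give no direct bound on the Hausdorff measure of $\Reg_n\setminus\Reg_n^*$.
\medskip

In this note:
\begin{itemize}
\item we prove \eqref{eq:question}, and find the optimal bound on the dimension of $\Reg_n\setminus\Reg_n^*$;
\item we describe the $\meas$-negligible sets in terms of the distance alone;
\item we estimate the Hausdorff measure of balls which are close to Euclidean at all locations and scales.
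\end{itemize}

\subsection*{Existence of the density in codimension two}

\begin{theorem}[See Theorem \ref{thm:density} below]\label{thm:main}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $N<\infty$. Then $\Reg_1=\Reg_1^*$, and
\[
\dim_H(\Reg_k\setminus\Reg_k^*)\le k-2\qquad\text{for every }k\ge2\,.
\]
In particular, if $n$ is the essential dimension, then $\haus^n\res\Reg_n=\theta_n^{-1}\meas$ and $\haus^k(\Reg_k)=0$ for $k\ne n$.
\end{theorem}

The proof plays two estimates for a harmonic chart against each other. At a regular point the differential of the chart can degenerate, but more slowly than any power of the scale. This is a pointwise form of the transformation theorem of Cheeger, Jiang and Naber \cite{CJN21}; see \cite{HP23,HH24} for versions that allow collapse. On the other hand, outside a set of codimension two the scale invariant energy of the Hessian decays like a positive power of the scale. Hence the normalized chart has errors which are summable over all scales, and an integration by parts turns this into convergence of the volume ratio.

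The exceptional set does occur, even in spaces with no singular points.

\begin{theorem}[See Section \ref{sec:example}]\label{thm:exintro}
For every $n\ge3$ and $N>n$ there is a compact $\RCD(K,N)$ space, for some $K\in\setR$, such that $X=\Reg_n$ and $\Reg_n\setminus\Reg_n^*$ has non $\sigma$-finite $\haus^{n-2}$-measure. It is a Ricci limit space when $N\ge n+2$ is an integer.
\end{theorem}

We do not know whether $\Reg_k\setminus\Reg_k^*$ always has zero capacity, nor whether it is empty for $k=2$.

\subsection*{A metric description of negligible sets}

Two reference measures which make the same metric space an $\RCD$ space of finite dimension are mutually absolutely continuous, see \cite{Kell17}. Theorem \ref{thm:main} identifies their common null sets. A set $B\subset X$ is \emph{purely $n$-unrectifiable} if $\haus^n(B\cap f(A))=0$ for every $A\subset\setR^n$ and every Lipschitz map $f:A\to X$.

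\begin{theorem}[See Section \ref{sec:null}]\label{thm:null}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space of essential dimension $n$. A Borel set $B\subset X$ satisfies $\meas(B)=0$ if and only if it is purely $n$-unrectifiable.
\end{theorem}

\subsection*{Volume of Reifenberg flat balls}

Our last result is a quantitative form of \eqref{eq:question}. A ball is called $(k,\delta)$-flat if, after normalization, the space is $\delta$-close to $\setR^k$ at that location and scale; see Definition \ref{def:flat}.

\begin{theorem}[See Section \ref{sec:volume}]\label{thm:volume}
For every $\eps>0$ there is $\delta=\delta(N,\eps)>0$ with the following property. Let $(X,\dist,\meas)$ be an $\RCD(-\delta,N)$ space and let $p\in X$. If $B_r(x)$ is $(k,\delta)$-flat for all $x\in B_2(p)$ and $0<r\le1$, then
\[
\big|\haus^k(B_1(p))-\omega_k\big|\le\eps\,.
\]
\end{theorem}

For $k=N$ this follows from \cite{Colding97,DPG18}. For $k<N$ we assume no bound on the density of $\meas$, and the proof does not compare $\haus^k$ with $\meas$.

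\section{Preliminaries}

\subsection{Basic notation}

We assume familiarity with $\RCD(K,N)$ spaces and with pointed measured Gromov--Hausdorff (pmGH) convergence, see \cite{Gigli18,GMS15}. Throughout, $N<\infty$, the space is not a point and $\meas$ has full support. We write $\omega_k$ for the volume of the unit ball of $\setR^k$ and $I$ for the identity matrix. Inequalities between symmetric matrices are inequalities between quadratic forms.

The measure $\meas$ is locally uniformly doubling \cite{Sturm06}. By \cite{Rajala12}, for $r\le10$ and $f\in H^{1,2}(B_{2r}(x))$,
\begin{equation}\label{eq:PI}
\fint_{B_r(x)}\Big|f-\fint_{B_r(x)}f\di\meas\Big|\di\meas\le C(K,N)\,r\fint_{B_{2r}(x)}|\nabla f|\di\meas\,.
\end{equation}
If $\nu$ is a Radon measure on an open set $\Omega\subset X$ and $s>0$, then by \cite[Theorem 2.4.3]{AT04}
\begin{equation}\label{eq:upperdens}
\haus^s\Big(\Big\{x\in\Omega\,:\,\limsup_{r\to0}r^{-s}\nu(B_r(x))=\infty\Big\}\Big)=0\,.
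\end{equation}

\subsection{Harmonic functions}

Harmonic functions are locally Lipschitz. By \cite{Jiang14} and \eqref{eq:PI}, if $v$ is harmonic on $B_{2r}(x)$ and $r\le10$, then
\begin{equation}\label{eq:grad}
\big\||\nabla v|\big\|^2_{L^\infty(B_r(x))}\le C(K,N)\fint_{B_{2r}(x)}|\nabla v|^2\di\meas\,.
\end{equation}
For a harmonic map $u=(u_1,\dots,u_k)$ we set
\[
g_u:=(\nabla u_a\cdot\nabla u_b)_{a,b=1}^k\,,\qquad G_u(x,r):=\fint_{B_r(x)}g_u\di\meas\,.
\]
The second order calculus of \cite[Section 3.3]{Gigli18}, localized with the cut-off functions of \cite{MN19}, gives $|\Hess u|\in L^2_{\rm loc}$, $g_u\in H^{1,2}_{\rm loc}$ and $|\nabla g_u|\le C(k)|\nabla u||\Hess u|$. So, if $|\nabla u|\le L$ on $B_{2r}(x)$, then \eqref{eq:PI} yields
\begin{equation}\label{eq:osc}
\fint_{B_r(x)}|g_u-G_u(x,r)|\di\meas\le C(K,N)\,L\,r\Big(\fint_{B_{2r}(x)}|\Hess u|^2\di\meas\Big)^{1/2}.
\end{equation}

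We need the following case of the stability results of Ambrosio and Honda \cite{AH17,AH18}.

\begin{theorem}\label{thm:stab}
Let $(X_i,\dist_i,\meas_i,x_i)$ be $\RCD(K,N)$ spaces converging in the pmGH sense to $(\setR^k,\dist_{eucl},c\Leb^k,0)$, and let $R>0$.
\begin{itemize}
\item[i)] Let $u^i:B_R(x_i)\to\setR^l$ be harmonic, with $u^i(x_i)=0$ and $G_{u^i}(x_i,R)$ bounded. Then a subsequence converges locally uniformly to a harmonic map $u$ on $B_R(0)$, with $\tr G_u(0,R)\le\liminf_i\tr G_{u^i}(x_i,R)$. Moreover $G_{u^i}(y_i,r)\to G_u(y,r)$ whenever $y_i\to y$ and $\bar B_r(y)\subset B_R(0)$.
\item[ii)] There are harmonic maps $u^i:B_R(x_i)\to\setR^k$ as in i) which converge to the identity.
\end{itemize}
\end{theorem}

If $v$ is a harmonic function on $B_R(0)\subset\setR^k$, the expansion of $\nabla v$ in homogeneous harmonic polynomials gives
\begin{equation}\label{eq:series}
G_v(0,r)=\sum_{m\ge0}c_mr^{2m}\,,\qquad c_m\ge0\,,\quad 0<r\le R\,,
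\end{equation}
and $v$ is affine if $c_m=0$ for all $m\ge1$.

\subsection{Regular points and splitting maps}

For $x\in X$ and $r>0$ let $X_{x,r}:=(X,r^{-1}\dist,\meas(B_r(x))^{-1}\meas,x)$. By definition, $x\in\Reg_k$ if $X_{x,r}$ converges to $\mathbb E^k:=(\setR^k,\dist_{eucl},\omega_k^{-1}\Leb^k,0)$ as $r\to0$. Then $\meas(B_{2r}(x))/\meas(B_r(x))\to2^k$. Hence, for every $\eps>0$,
\begin{equation}\label{eq:volgrowth}
\meas(B_r(x))\ge r^{k+\eps}\qquad\text{for all sufficiently small }r\,.
\end{equation}

Fix a distance $\mathsf D$ which metrizes pmGH convergence of normalized pointed $\RCD(-1,N)$ spaces.

\begin{definition}\label{def:flat}
A ball $B_r(x)$, $r\le1$, in an $\RCD(-1,N)$ space is \emph{$(k,\delta)$-flat} if $\mathsf D(X_{x,r},\mathbb E^k)\le\delta$.
\end{definition}

The next two lemmas are standard, and are used only in Section \ref{sec:volume}. For the first one see \cite[Section 3]{BPS19}.

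\begin{lemma}\label{lem:split}
There is $L=L(N)$ and, for every $\sigma>0$, there is $\delta=\delta(N,\sigma)>0$ with the following property. If $B_1(y)$ is a $(k,\delta)$-flat ball in an $\RCD(-\delta,N)$ space, then there is an $L$-Lipschitz harmonic map $u:B_{10}(y)\to\setR^k$ with $u(y)=0$ and
\[
\fint_{B_{10}(y)}\big(|g_u-I|+|\Hess u|^2\big)\di\meas\le\sigma\,.
\]
\end{lemma}

\begin{lemma}\label{lem:isom}
For every $\eta>0$ there is $\sigma_0=\sigma_0(N,\eta)>0$ with the following property. Let $B_t(x)$ be $(k,\sigma_0)$-flat, and let $u:B_{4t}(x)\to\setR^k$ be harmonic with $\fint_{B_{4t}(x)}|g_u-I|\di\meas\le\sigma_0$. Then:
\begin{itemize}
\item[i)] $\big||u(z)-u(x)|-\dist(z,x)\big|\le\eta t$ for all $z\in B_{3t}(x)$;
\item[ii)] every point of $\bar B_t(u(x))$ is within distance $\eta t$ of a point of $u(B_t(x))$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a contradicting sequence and rescale it so that $t=1$ and $u(x)=0$. By Theorem \ref{thm:stab} it subconverges to a harmonic map $u$ on $B_4(0)\subset\setR^k$ with $g_u=I$. Then $0=\Delta|\nabla u_a|^2=2|\Hess u_a|^2$, so $u$ is a linear isometry. This contradicts the locally uniform convergence.
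\end{proof}

\section{The density at regular points}

In this section we prove Theorems \ref{thm:main} and \ref{thm:null}.

We first fix a countable family of harmonic functions. Call a ball \emph{rational} if its radius is rational and its centre lies in a fixed countable dense subset of $X$. For each rational ball $B$, the harmonic functions in $H^{1,2}(B)$ form a separable space for the seminorm $\||\nabla v|\|_{L^2(B)}$, and we choose a countable dense subset of it. Let $\mathcal U$ be the union of these subsets. Let $\mathcal U^k$ be the set of $k$-tuples of elements of $\mathcal U$ defined on the same ball.

\begin{theorem}\label{thm:density}
For every $k\ge1$ there is a set $Z_k\subset X$, with $Z_1=\emptyset$ and $\dim_HZ_k\le k-2$ for $k\ge2$, such that $\Reg_k\setminus Z_k\subset\Reg_k^*$. Moreover, for every $\eps>0$, the set $\Reg_k\setminus Z_k$ is covered by countably many sets which are $(1+\eps)$-bi-Lipschitz to subsets of $\setR^k$.
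\end{theorem}

The proof has two steps. The first one applies at every regular point.

\begin{proposition}\label{prop:slow}
Let $x\in\Reg_k$. There is $u\in\mathcal U^k$, defined near $x$, such that $G(r):=G_u(x,r)$ is positive definite for small $r$ and the following hold.
\begin{itemize}
\item[i)] Every sequence $r_i\downarrow0$ has a subsequence along which the maps $r_i^{-1}G(r_i)^{-1/2}(u-u(x))$, viewed on $X_{x,r_i}$, converge locally uniformly to a linear isometry of $\setR^k$.
\item[ii)] $G(r)^{-1/2}G(2r)G(r)^{-1/2}\to I$ as $r\to0$. In particular, for every $\eps>0$ we have $G(r)\ge r^\eps I$ for all sufficiently small $r$.
\end{itemize}
\end{proposition}

The second step shows that any power decay of the Hessian prevents both the chart and the measure from degenerating.

\begin{proposition}\label{prop:dens}
Let $x$ and $u$ be as in Proposition \ref{prop:slow}. Assume that, for some $s>k-2$,
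\begin{equation}\label{eq:hessdecay}
\limsup_{r\to0}r^{-s}\int_{B_r(x)}|\Hess u|^2\di\meas<\infty\,.
\end{equation}
Then $x\in\Reg_k^*$, and there is an invertible matrix $A$ such that
\begin{equation}\label{eq:pointiso}
\lim_{y\to x}\frac{|A(u(y)-u(x))|}{\dist(x,y)}=1\,.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:density} and \ref{thm:main}]
For $s\ge0$ let $W_s$ be the set of points $x$ which lie in the domain of some $v\in\mathcal U$ with
\[
\limsup_{r\to0}r^{-s}\int_{B_r(x)}|\Hess v|^2\di\meas=\infty\,.
\]
Each $|\Hess v|^2\meas$ is a Radon measure on the domain of $v$, and $\mathcal U$ is countable. Hence $W_0=\emptyset$, and $\haus^s(W_s)=0$ for $s>0$ by \eqref{eq:upperdens}. Put
\[
Z_k:=\bigcap\big\{W_s\,:\,s\ge0,\ s>k-2\big\}\,.
\]
Then $Z_1=\emptyset$ and $\dim_HZ_k\le k-2$ for $k\ge2$. If $x\in\Reg_k\setminus Z_k$, the map given by Proposition \ref{prop:slow} satisfies \eqref{eq:hessdecay} for some $s>k-2$. So $x\in\Reg_k^*$ and \eqref{eq:pointiso} holds.

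Given $u\in\mathcal U^k$, a rational matrix $A$ and an integer $j\ge1$, consider the set of those $x$ such that $u$ is defined on $B_{1/j}(x)$ and
\[
(1+\eps)^{-1}\dist(x,y)\le|A(u(y)-u(x))|\le(1+\eps)\dist(x,y)\qquad\text{for all }y\in B_{1/j}(x)\,.
\]
By \eqref{eq:pointiso}, these countably many sets cover $\Reg_k\setminus Z_k$. Split each of them into countably many pieces of diameter less than $1/j$. On each piece $Au$ is $(1+\eps)$-bi-Lipschitz. This proves Theorem \ref{thm:density}.

In particular \eqref{eq:question} holds, and the last assertions of Theorem \ref{thm:main} follow from Theorem \ref{thm:known}.
\end{proof}

\subsection{Harmonic charts at a regular point}

Proposition \ref{prop:slow} rests on a three circles lemma, of the kind used in \cite{Ding04,Xu16}.

\begin{lemma}\label{lem:three}
Let $x\in\Reg_k$. There is $\rho>0$ such that, for every $r\le\rho$ and every harmonic function $v\in H^{1,2}(B_r(x))$,
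\[
G_v(x,r)\le2G_v(x,r/2)\quad\Longrightarrow\quad G_v(x,r/2)\le2G_v(x,r/4)\,.
\]
\end{lemma}

\begin{proof}
Suppose that the implication fails for functions $v_i$ and radii $r_i\to0$. Then $G_{v_i}(x,r_i/2)>0$, and we normalize this quantity to be $1$. By Theorem \ref{thm:stab}, the functions $(v_i-v_i(x))/r_i$ on $X_{x,r_i}$ subconverge to a harmonic function $v$ on $B_1(0)\subset\setR^k$ with
\[
G_v(0,1)\le2\,,\qquad G_v(0,1/2)=1\,,\qquad G_v(0,1/4)\le1/2\,.
\]
With the notation of \eqref{eq:series},
\[
\sum_{m\ge0}c_m\big(1-2\cdot4^{-m}\big)^2=G_v(0,1)-4G_v(0,1/2)+4G_v(0,1/4)\le0\,.
\]
None of the factors $1-2\cdot4^{-m}$ vanishes. Hence all the $c_m$ are zero, which contradicts $G_v(0,1/2)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slow}]
Let $\rho$ be given by Lemma \ref{lem:three}. By Theorem \ref{thm:stab} ii), there are $r_0\le\min\{\rho,1\}$ and a harmonic map $u:B_{3r_0}(x)\to\setR^k$ such that
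\begin{equation}\label{eq:start}
0<G_u(x,r_0)<2G_u(x,r_0/2)\,.
\end{equation}
Choose a rational ball $B$ with $B_{r_0}(x)\subset B\subset B_{2r_0}(x)$. The conditions \eqref{eq:start} persist under perturbations of $u$ with small gradient in $L^2(B)$. So we may assume that $u\in\mathcal U^k$.

Apply Lemma \ref{lem:three} repeatedly to the functions $\xi\cdot u$, $\xi\in\setR^k$. We get $G(2^{-j}r_0)\le2G(2^{-j-1}r_0)$ for all $j\ge0$. By the doubling property,
\begin{equation}\label{eq:lineargrowth}
G(t)\le C\,\frac tr\,G(r)\qquad\text{for }0<r\le t\le r_0\,.
\end{equation}
Taking $t=r_0$ shows that $G(r)$ is positive definite for $r\le r_0$.

Let $r_i\downarrow0$, and consider $v^i:=r_i^{-1}G(r_i)^{-1/2}(u-u(x))$ on $X_{x,r_i}$. On this space
\[
G_{v^i}(x,R)=G(r_i)^{-1/2}G(Rr_i)G(r_i)^{-1/2}\,.
\]
This matrix equals $I$ for $R=1$, and it is at most $CRI$ for $1\le R\le r_0/r_i$ by \eqref{eq:lineargrowth}. By Theorem \ref{thm:stab} and a diagonal argument, a subsequence converges to a harmonic map $v:\setR^k\to\setR^k$ with $v(0)=0$, $G_v(0,1)=I$ and $G_v(0,R)\le CRI$ for $R\ge1$. By \eqref{eq:series} the map $v$ is linear, and then $g_v=I$. This proves i).

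Along the same subsequence, $G_{v^i}(x,2)\to G_v(0,2)=I$. This proves the first part of ii). Given $\eps>0$, it follows that $G(r)\ge2^{-\eps/2}G(2r)$ for small $r$. Iterating up to a fixed scale and using \eqref{eq:lineargrowth} there, we obtain $G(r)\ge cr^{\eps/2}I$ with $c>0$. This gives the second part.
\end{proof}

\subsection{Convergence of the volume ratio}

\begin{proof}[Proof of Proposition \ref{prop:dens}]
All balls in $X$ are centred at $x$ and all radii are small. Constants may depend on $x$ and $u$, but not on the radius.
\smallskip

\textbf{Step 1: the chart does not degenerate.}
Let $\alpha:=(s-k+2)/4>0$. Use \eqref{eq:volgrowth} and Proposition \ref{prop:slow} ii) with $\eps=\alpha$. Together with \eqref{eq:hessdecay}, they give
\[
r^2\,|G(r)^{-1}|\fint_{B_{2r}}|\Hess u|^2\di\meas\le Cr^{2-\alpha+s-k-\alpha}=Cr^{2\alpha}\,.
\]
Since $G(4r)\le CG(r)$, the gradient of $G(r)^{-1/2}u$ is bounded by $C$ on $B_{2r}$, by \eqref{eq:grad}. Applying \eqref{eq:osc} to this map, we find
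\begin{equation}\label{eq:normosc}
\fint_{B_r}\big|G(r)^{-1/2}g_uG(r)^{-1/2}-I\big|\di\meas\le Cr^\alpha\,.
\end{equation}
By the doubling property,
\begin{equation}\label{eq:step}
(1-Cr^\alpha)G(r)\le G(t)\le(1+Cr^\alpha)G(r)\qquad\text{for }r/2\le t\le r\,.
\end{equation}
The errors are summable over dyadic radii. Hence $G(r)$ stays between two positive multiples of $I$ as $r\to0$. Then \eqref{eq:step} shows that $G(r)$ converges to a positive definite matrix $G_0$, with $|G(r)-G_0|\le Cr^\alpha$.

Set $A:=G_0^{-1/2}$ and $w:=A(u-u(x))$. This makes the gradients orthonormal at $x$, as for the good coordinates of \cite{BPS21}. By \eqref{eq:normosc},
\begin{equation}\label{eq:holder}
\fint_{B_r}|g_w-I|\di\meas\le Cr^\alpha\,.
\end{equation}
By Proposition \ref{prop:slow} i), the maps $w/r_i$ on $X_{x,r_i}$ subconverge to linear isometries for every $r_i\downarrow0$. Given $y_i\to x$, the choice $r_i=\dist(x,y_i)$ proves \eqref{eq:pointiso}.
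\smallskip

\textbf{Step 2: a smoothed volume ratio converges.}
By \eqref{eq:pointiso} there is $R>0$ such that
\[
\tfrac12\dist(x,\cdot)\le|w|\le2\dist(x,\cdot)\qquad\text{on }B_R\,.
\]
Fix a smooth function $\varphi:[0,\infty)\to[0,1]$ with $\varphi=1$ on $[0,1/2]$ and $\varphi=0$ on $[1,\infty)$. For $r<R/4$ define
\[
\Phi(r):=r^{-k}\int_{B_R}\varphi(|w|/r)\di\meas\,.
\]
The integrand equals $1$ on $B_{r/4}$ and vanishes outside $B_{2r}$. In particular $\Phi(r)\ge r^{-k}\meas(B_{r/4})$.

Test the equation $\Delta w_a=0$ against the Lipschitz function $w_a\varphi(|w|/r)$, which has compact support in $B_R$, and sum over $a$. With $e:=w/|w|$, and with $\varphi,\varphi'$ evaluated at $|w|/r$, the result is
\[
\int_{B_R}\Big(\varphi\tr g_w+\frac{|w|}r\varphi'\,g_we\cdot e\Big)\di\meas=0\,.
\]
Therefore
\begin{align*}
r\Phi'(r)&=-r^{-k}\int_{B_R}\Big(k\varphi+\frac{|w|}r\varphi'\Big)\di\meas\\
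&=r^{-k}\int_{B_R}\Big(\varphi\tr(g_w-I)+\frac{|w|}r\varphi'\,(g_w-I)e\cdot e\Big)\di\meas\,.
\end{align*}
By \eqref{eq:holder} and the doubling property,
\[
|r\Phi'(r)|\le Cr^{\alpha-k}\meas(B_{2r})\le Cr^\alpha\Phi(r)\,.
\]
So $(\log\Phi)'$ is integrable near $0$, and $\Phi(r)$ has a limit in $(0,\infty)$ as $r\to0$.

Finally, \eqref{eq:pointiso} and the convergence of $X_{x,r}$ to $\mathbb E^k$ give
\[
\lim_{r\to0}\frac{r^k\Phi(r)}{\meas(B_r)}=\frac1{\omega_k}\int_{\setR^k}\varphi(|z|)\di z\in(0,\infty)\,.
\]
Hence $\meas(B_r)/r^k$ has a limit in $(0,\infty)$, that is, $x\in\Reg_k^*$.
\end{proof}

\subsection{Negligible sets}\label{sec:null}

\begin{lemma}\label{lem:unrect}
If $n$ is the essential dimension of $X$, then $X\setminus\Reg_n$ is purely $n$-unrectifiable.
\end{lemma}

\begin{proof}
Let $f:A\to X$ be Lipschitz, where we may assume that $A\subset\setR^n$ is closed. By Kirchheim's theorem \cite{Kirchheim94}, at almost every density point $a$ of $A$ there is a seminorm $\|\cdot\|_a$ such that
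\[
\dist(f(b),f(b'))=\|b-b'\|_a+o(|b-a|+|b'-a|)\qquad\text{for }b,b'\in A\,.
\]
By his area formula, $\haus^n$-almost every point of $f(A)$ has the form $x=f(a)$, where $a$ is such a point and $\|\cdot\|_a$ is a norm. We claim that $x\in\Reg_n$.

Let $Y$ be a tangent cone at $x$. It is an $\RCD(0,N)$ space containing an isometric copy $V$ of $(\setR^n,\|\cdot\|_a)$, with the origin at the base point. By the splitting theorem \cite{Gigli13}, $Y=\setR^l\times Y'$ as a metric measure space, where $Y'$ contains no line. A line in a product projects to a line or to a point in each factor. Since $V$ is a union of lines through the base point, it lies in a single copy of $\setR^l$. Hence $l\ge n$.

The essential dimension is lower semicontinuous under pmGH convergence \cite{Kitabeppu19}, so that of $Y$ is at most $n$. Therefore $l=n$ and $Y'$ is a point, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
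If $\meas(B)=0$, then $\haus^n(B\cap\Reg_n)=0$ by Theorem \ref{thm:main}. So $B$ is purely $n$-unrectifiable by Lemma \ref{lem:unrect}. Conversely, if $B$ is purely $n$-unrectifiable, then $\haus^n(B\cap\Reg_n)=0$ by Theorem \ref{thm:density}. So $\meas(B)=0$ by Theorem \ref{thm:known}.
\end{proof}

\section{Hausdorff measure of Reifenberg flat balls}\label{sec:volume}

Theorem \ref{thm:volume} is obtained by iterating a covering statement. Its proof uses a maximal function of the Hessian weighted by the radius, a device which we take from \cite[Section 3]{BPS19}. Here the weight compensates for the lack of a lower bound on the density. In this section $C$ and $c$ depend only on $N$.

\begin{proposition}\label{prop:cover}
For every $0<\eta<1/10$ there is $\delta=\delta(N,\eta)>0$ with the following property. Let $(X,\dist,\meas)$ be an $\RCD(-\delta,N)$ space, let $r\le1$, and assume that $B_t(x)$ is $(k,\delta)$-flat for all $x\in B_r(y)$ and $t\le r$. Then there are a set $S\subset B_r(y)$ and countably many balls $B_{r_i}(y_i)$, with $y_i\in B_r(y)$, which cover $B_r(y)\setminus S$ and satisfy
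\[
\big|\haus^k(S)-\omega_kr^k\big|\le C\eta r^k\,,\qquad\sum_ir_i^k\le(\eta r)^k\,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Apply Proposition \ref{prop:cover} to $B_1(p)$, then to each of the new balls, and so on. The balls of the $j$-th generation have radii at most $\eta^j$, so all of them are contained in $B_2(p)$. The $k$-th powers of their radii add up to at most $\eta^{kj}$. Hence the points which are covered by balls of every generation form an $\haus^k$-negligible set. All other points of $B_1(p)$ belong to one of the sets $S$. It follows that
\[
\omega_k-C\eta\le\haus^k(B_1(p))\le(\omega_k+C\eta)\sum_{j\ge0}\eta^{kj}\,,
\]
and it suffices to take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
By scaling we may assume that $r=1$. We choose $\sigma$ small in terms of $N$ and $\eta$, and then $\delta\le\sigma$ small in terms of $N$ and $\sigma$. Let $u:B_{10}(y)\to\setR^k$ be given by Lemma \ref{lem:split}. For $x\in B_1(y)$, let $\tau(x)$ be the supremum of the radii $t\in(0,1]$ such that
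\begin{equation}\label{eq:bad}
t\fint_{B_{8t}(x)}|\Hess u|^2\di\meas>\sqrt\sigma\,,
\end{equation}
with $\tau(x):=0$ if there are none. Set $S:=\{x\in B_1(y):\tau(x)=0\}$.
\smallskip

\textbf{Step 1: the balls.}
For $x\in B_1(y)\setminus S$ choose $t(x)>\tau(x)/2$ satisfying \eqref{eq:bad}. By Vitali's lemma there are disjoint balls $B_{8t_i}(y_i)$, with $t_i=t(y_i)$, such that every $B_{8t(x)}(x)$ meets one of them with $t(x)\le2t_i$. For such an index $i$,
\begin{equation}\label{eq:vitali}
\dist(x,y_i)\le24t_i\,,\qquad\tau(x)\le4t_i\,.
\end{equation}
If $\delta$ is small, flatness gives $\meas(B_{t/2}(x))\ge2^{-k-1}\meas(B_t(x))$ for $x\in B_1(y)$ and $t\le1$. Hence $\meas(B_t(x))\ge ct^{k+1}\meas(B_{10}(y))$. By \eqref{eq:bad},
\begin{equation}\label{eq:content}
c\sum_it_i^k\le\sum_i\frac{\meas(B_{8t_i}(y_i))}{t_i\,\meas(B_{10}(y))}\le\frac1{\sqrt\sigma}\fint_{B_{10}(y)}|\Hess u|^2\di\meas\le\sqrt\sigma\,.
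\end{equation}
For small $\sigma$, the radii $r_i:=25t_i$ have the required properties, and $\tau<1/2$ on $B_1(y)$.
\smallskip

\textbf{Step 2: the upper bound for $\haus^k(S)$.}
Let $x\in B_1(y)$ and $\tau(x)<t\le1$. By \eqref{eq:osc},
\[
\fint_{B_{4t'}(x)}|g_u-G_u(x,4t')|\di\meas\le C\sigma^{1/4}\sqrt{t'}\qquad\text{for all }t'\in[t,1]\,.
\]
Since $|G_u(x,4)-I|\le C\sigma$, summing over dyadic scales gives $\fint_{B_{4t}(x)}|g_u-I|\di\meas\le C\sigma^{1/4}$. So Lemma \ref{lem:isom} applies to $u$ on $B_t(x)$.

For distinct $x,x'\in S$, part i) with $t=\dist(x,x')/2$ gives
\begin{equation}\label{eq:bilip}
(1-\eta)\dist(x,x')\le|u(x)-u(x')|\le(1+\eta)\dist(x,x')\,.
\end{equation}
Part i) on $B_1(y)$ gives $u(S)\subset B_{1+\eta}(0)$. Hence $\haus^k(S)\le\omega_k+C\eta$.
\smallskip

\textbf{Step 3: the lower bound for $\haus^k(S)$.}
We claim that
\begin{equation}\label{eq:onto}
B_{1-3\eta}(0)\subset u(S)\cup\bigcup_iB_{Ct_i}(u(y_i))\,.
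\end{equation}
Let $|z|<1-3\eta$. By Lemma \ref{lem:isom} ii) there is $x_1\in B_{1-3\eta}(y)$ with $|u(x_1)-z|\le\eta$. Suppose that $x_j$ has been found with $|u(x_j)-z|\le\eta^j$. If $\tau(x_j)<\eta^j$, the same statement gives $x_{j+1}\in B_{\eta^j}(x_j)$ with $|u(x_{j+1})-z|\le\eta^{j+1}$. All these points lie in $B_{1-\eta}(y)$.

If the procedure stops at $x_j$, then $\tau(x_j)\ge\eta^j\ge|u(x_j)-z|$. If it does not stop, the points converge to some $x\in B_1(y)$ with $u(x)=z$. In both cases there is $x\in B_1(y)$ with $|u(x)-z|\le\tau(x)$. If $\tau(x)=0$, then $z\in u(S)$. Otherwise $z\in B_{Ct_i}(u(y_i))$ for some $i$, by \eqref{eq:vitali} and the Lipschitz bound on $u$. This proves \eqref{eq:onto}.

By \eqref{eq:content}, \eqref{eq:bilip} and \eqref{eq:onto},
\[
(1+\eta)^k\haus^k(S)\ge\omega_k(1-3\eta)^k-C\sqrt\sigma\,,
\]
which completes the proof.
\end{proof}

\section{An example}\label{sec:example}

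We prove Theorem \ref{thm:exintro}. The space is a time change of a flat torus, in the sense of \cite{Sturm18,HS22}, by a factor which diverges slowly along a subtorus of codimension two.

Let $n\ge3$ and $N>n$. Let $X:=\setR^n/4\mathbb Z^n$, with the flat metric $g_\flat$ and the flat distance $\dist_\flat$. Let $Z:=\{x_1=x_2=0\}$ and $\varrho:=\dist_\flat(\cdot,Z)$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$. For $0\le\eps\le1/2$ put
\[
h_\eps:=1-\tfrac12\chi(\varrho)\log(\varrho^2+\eps^2)\,,\qquad a:=\frac{N-n}{(n-2)(N-2)}\,.
\]
Then $h_\eps\ge1$, and $h_\eps$ increases as $\eps\downarrow0$. For $\eps>0$ let $\dist_\eps$ be the distance of the smooth metric $g_\eps:=h_\eps^{2a}g_\flat$, and let $\meas_\eps:=h_\eps^{2a}\Leb^n$. Finally set $\dist:=\sup_{\eps>0}\dist_\eps$ and $\meas:=h_0^{2a}\Leb^n$.

\begin{proposition}
The triple $(X,\dist,\meas)$ is a compact $\RCD(K,N)$ space for some $K\in\setR$. It satisfies $\Reg_n=X$ and $\Reg_n^*=X\setminus Z$, and $\haus^{n-2}\res Z$ is not $\sigma$-finite. If $N\ge n+2$ is an integer, it is a Ricci limit space.
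\end{proposition}

\begin{proof}
\textbf{Step 1: the curvature bound.}
Let $\eps>0$ and $\psi:=a\log h_\eps$. Then $g_\eps=e^{2\psi}g_\flat$, and $\meas_\eps=e^{-f}\mathrm{vol}_{g_\eps}$ with $f=(n-2)\psi$. In terms of flat derivatives,
\begin{align*}
\Ric_{g_\eps}&=-(n-2)(\nabla^2\psi-\di\psi\otimes\di\psi)-\big(\Delta\psi+(n-2)|\nabla\psi|^2\big)g_\flat\,,\\
\Hess_{g_\eps}\psi&=\nabla^2\psi-2\di\psi\otimes\di\psi+|\nabla\psi|^2g_\flat\,.
\end{align*}
Since $a^{-1}=(n-2)+(n-2)^2/(N-n)$, we obtain
\[
\Ric_{g_\eps}+\Hess_{g_\eps}f-\frac{\di f\otimes\di f}{N-n}=-\Delta\psi\,g_\flat-\frac1a\di\psi\otimes\di\psi\ge-a\frac{\Delta h_\eps}{h_\eps}\,g_\flat\,.
\]
The function $h_\eps$ is superharmonic on $\{\varrho<1/4\}$, and it is bounded in $C^2$ elsewhere, uniformly in $\eps$. Moreover $h_\eps\ge1$ and $g_\flat\le g_\eps$. Hence $(X,\dist_\eps,\meas_\eps)$ is an $\RCD(K,N)$ space for some $K\le0$ independent of $\eps$.
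\smallskip

\textbf{Step 2: passage to the limit.}
For $0<t\le1/4$ let $\lambda(t):=(1+\log(1/t))^a$ and $\Lambda(t):=\int_0^t\lambda$. As $t\to0$ we have
\begin{equation}\label{eq:slowvar}
\lambda(t)\to\infty\,,\qquad\frac{\Lambda(t)}{t\lambda(t)}\to1\,,\qquad\frac{\lambda(bt)}{\lambda(t)}\to1\quad\text{for every }b>0\,.
\end{equation}
Given $y,y'\in X$, move each of them radially into $\{\varrho\ge t\}$ if necessary. Join the resulting points by a shortest flat segment, and replace its part in $\{\varrho<t\}$ by a path on the cylinder $\{\varrho=t\}$. The middle path has flat length at most $\dist_\flat(y,y')+2t+\pi t$, and $h_\eps^a\le\lambda(t)$ along it. Therefore
\begin{equation}\label{eq:upperd}
\dist_\flat(y,y')\le\dist_\eps(y,y')\le\dist(y,y')\le\lambda(t)\big(\dist_\flat(y,y')+6t\big)+2\Lambda(t)\,.
\end{equation}
So $\dist$ is a distance which induces the topology of the torus, and $\dist_\eps\to\dist$ uniformly by Dini's theorem. Also $\meas_\eps\to\meas$ by monotone convergence. By stability \cite{GMS15}, $(X,\dist,\meas)$ is an $\RCD(K,N)$ space.

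If $N\ge n+2$ is an integer, each $(X,\dist_\eps,\meas_\eps)$ is, up to a constant factor in the measure, a limit of warped products on $X\times S^{N-n}$ with Ricci curvature at least $K$, by \cite{Lott03}. Hence $(X,\dist,\meas)$ is a Ricci limit space.
\smallskip

\textbf{Step 3: tangent cones.}
Off $Z$ the space is locally a smooth weighted manifold, so $X\setminus Z\subset\Reg_n^*$. Let $x\in Z$ and $R\ge1$, and let $s>0$ be small. Denote by $B^\flat_T$ the flat ball of radius $T$ centred at $x$.

A curve joining $y,y'\in B^\flat_{Rs}$ has flat length at least $\dist_\flat(y,y')$ inside $B^\flat_{3Rs}$. Since $h_\eps$ is decreasing in $\varrho$ there, letting $\eps\to0$ gives
\begin{equation}\label{eq:lowerd}
\dist(y,y')\ge\lambda(3Rs)\,\dist_\flat(y,y')\,.
\end{equation}
In the same way, $\dist(x,\cdot)\ge Rs\,\lambda(Rs)$ outside $B^\flat_{Rs}$. Now use \eqref{eq:upperd} with $t=bs$, let $s\to0$ using \eqref{eq:slowvar}, and then let $b\to0$. We conclude that, in the coordinates $z=(y-x)/s$, the distance $\dist/(s\lambda(s))$ converges locally uniformly to the Euclidean one, and that its balls around $x$ stay bounded.

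In the same coordinates, the measure $\meas/(s^n\lambda(s)^2)$ has density $\lambda(s\varrho(z))^2/\lambda(s)^2$, where $\varrho(z)=(z_1^2+z_2^2)^{1/2}$. This density tends to $1$ almost everywhere, and it is dominated by the locally integrable function $(1+\log^+(1/\varrho(z)))^{2a}$. Every small $r$ has the form $s\lambda(s)$, with $s\to0$ as $r\to0$. Hence $x\in\Reg_n$, and
\[
\frac{\meas(B_r(x))}{\omega_nr^n}=(1+o(1))\,\lambda(s)^{2-n}\to0\,.
\]
So $x\notin\Reg_n^*$.

Finally, by \eqref{eq:lowerd} the ratio $\dist/\dist_\flat$ on $Z\times Z$ tends to infinity uniformly as $\dist_\flat\to0$. Hence every subset of $Z$ with positive flat $(n-2)$-dimensional outer measure has infinite $\haus^{n-2}$-measure with respect to $\dist$. In particular $\haus^{n-2}\res Z$ is not $\sigma$-finite.
\end{proof}

\end{document}
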